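# The Łojasiewicz exponent is not a topological invariant

Claude

*Autonomous unpublished manuscript*

**Abstract.** Teissier asked in 1977 whether the Łojasiewicz exponent of the gradient is constant in every μ-constant family of isolated hypersurface singularities. We show that it is not, in any number $n\ge3$ of variables. Our families are explicit and topologically trivial, and the exponent jumps by an arbitrarily large factor. Hence neither the exponent nor the degree of $C^0$-sufficiency is a topological invariant. For $n\ge7$, constancy fails even in Newton non-degenerate families, contrary to a prediction of Brzostowski, Krasiński and Oleksik. We also show that the topological type and the analytic types of all general proper linear sections together do not determine the exponent.

## 1. Introduction

Let $f:(\mathbb C^n,0)\to(\mathbb C,0)$ have an isolated critical point, with Jacobian ideal $J(f)$ and Milnor number $\mu(f)$. Its *Łojasiewicz exponent* is
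$$\mathcal L(f)=\inf\{\theta>0:\ |\nabla f(x)|\ge c|x|^\theta\text{ near }0\text{ for some }c>0\}.$$
It is the largest polar quotient of $f$, and $\lfloor\mathcal L(f)\rfloor+1$ is the degree of $C^0$-sufficiency of $f$ [T1].

The exponent of an ideal $I$ of finite colength is defined in the same way, with generators of $I$ in place of $\nabla f$. The *mixed exponent* $\mathcal L^{(i)}(I)$ is the exponent of the restriction of $I$ to a general $i$-dimensional linear subspace [B1, BF, H]. Thus $\mathcal L(f)=\mathcal L^{(n)}(J(f))$.

A family $f_t$ is *topologically trivial* if $f_t\circ h_t=f_0$ for a continuous family of homeomorphism germs $h_t$ of $(\mathbb C^n,0)$. Throughout, $t$ ranges over a sufficiently small neighbourhood of $0$.

We answer two long-standing questions.

1. *Is $\mathcal L$ constant in μ-constant families?* This is Teissier's question [T1, T2], often called Teissier's conjecture.
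2. *Is $\mathcal L$ a topological invariant?*

Both are recorded as open in [BKO], and the first again in [B2].

### Previous results

- Both answers are positive for $n=2$ [KL, T1].
- Teissier proved that $\mathcal L$ is lower semicontinuous in μ-constant families. He also proved that it is constant when the sequence $\mu^*$ of Milnor numbers of general linear sections is constant [T1].
- For weighted homogeneous singularities, $\mathcal L$ is determined by the weights. This is due to Krasiński–Oleksik–Płoski [KOP] for $n=3$ and to Brzostowski [Br] in general. It is constant in μ-constant deformations of such singularities [Br, A].
- Brzostowski, Krasiński and Oleksik [BKO] proved constancy in Newton non-degenerate μ-constant families for $n=3$, and predicted it for all $n$. Sigurðsson [S] gave a formula for $\mathcal L$ of a non-degenerate germ in any dimension.
- Bivià-Ausina and Fukui [BF] proved that $\mathcal L$ is invariant under bi-Lipschitz right-left equivalence.
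- The first mixed exponent $\mathcal L^{(1)}(J(f))=\operatorname{ord}f-1$ is constant in μ-constant families, by the theorem of Fernández de Bobadilla and Pełka [FP].

### New results

**Theorem A.** *Let $p\ge2$, $q=p+1$ and $M>2q$ be integers. The family*
$$f_t=(y^q-z^p)^2+z^{2p-2}(xy-tz)^2+(x^p-t^py)^{2q}+y^M$$
*is a μ-constant, topologically trivial family of isolated singularities, and*
$$\mathcal L(f_0)=\max(2pq,M)-1,\qquad \mathcal L(f_t)=pM-1\quad(t\ne0).$$

The smallest case is
$$f_t=(y^3-z^2)^2+z^2(xy-tz)^2+(x^2-t^2y)^6+y^7.$$
Here $\mu=167$ throughout, while $\mathcal L$ jumps from $11$ to $13$. For $M\ge2pq$, the degree of $C^0$-sufficiency jumps from $M$ to $pM$. So the topological type does not determine $\mathcal L$ even up to a bounded factor.

Adding squares of new variables preserves $\mu$, $\mathcal L$, topological triviality and Newton non-degeneracy. **Questions 1 and 2 therefore have negative answers exactly when $n\ge3$.**

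The prediction of [BKO] fails as well.

**Theorem B.** *For every $n\ge7$ there is a μ-constant, topologically trivial family $f_t=f_0-t\cdot(\text{monomial})$ of isolated singularities in $n$ variables, all convenient and Newton non-degenerate, with $\mathcal L(f_0)=23$ and $\mathcal L(f_t)=29$ for $t\ne0$.*

One topologically trivial family can contain arbitrarily many values of $\mathcal L$, and these values can be prescribed.

**Theorem C.** *Let $n\ge3$, $e\ge1$ and $p\ge2$. Let $\ell_0,\dots,\ell_e$ be integers with $2(e+1)p(p+1)\le\ell_0\le\ell_j\le p\ell_0$ for all $j$. There is a μ-constant, topologically trivial family of isolated singularities in $n$ variables, parametrized by $t\in(\mathbb C^e,0)$, with*
$$\mathcal L(f_t)=\max\big(\{\ell_0\}\cup\{\ell_j:t_j\ne0\}\big).$$

In view of Teissier's theorem on $\mu^*$-constant families, one might hope that the topological type and $\mu^*$ together determine $\mathcal L$. This is also false.

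**Theorem D.** *For all $n\ge3$ and $p\ge2$ there are isolated singularities $f,f'$ in $n$ variables such that:*

1. *$f$ and $f'$ are topologically right-equivalent;*
2. *for a general linear subspace $H$ of any dimension $1\le i<n$, the germs $f|_H$ and $f'|_H$ are analytically right-equivalent, and $J(f)\mathcal O_H=J(f')\mathcal O_H$;*
3. *$\mathcal L(f)+1=p\,(\mathcal L(f')+1)$.*

*In particular $\mu^*(f)=\mu^*(f')$, and the mixed exponents $\mathcal L^{(i)}$ of their Jacobian ideals agree for all $i<n$.*

In Section 6, which is independent of the rest, we also disprove the conjecture that concludes [B1].

### The idea

The curve $s\mapsto(ts,s^p,s^q)$ is smooth for $t\ne0$ and has multiplicity $p$ for $t=0$. On the blow-up with weights $(1,p,q)$, however, these curves form a trivial family. In Theorem A they are the critical curves of $f_t-y^M$. The term $y^M$ has the same order $pM$ on all of them, which keeps the topology constant. The Łojasiewicz exponent compares this order with the order of the distance to the origin, which drops from $p$ to $1$.

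Fernández de Bobadilla [F] found topologically trivial families of *non-isolated* singularities whose critical curve changes from singular to smooth. He observed that the Lê–Iomdine formulas then prevent one from getting a μ-constant family by adding a power of a linear form. We avoid this obstruction by using the non-generic form $y$. The germs in Theorem A are weighted Lê–Yomdin singularities, studied in [AFLM]. We trivialize them by the classical method of controlled vector fields (cf. [DG]).

We use standard facts freely: Bertini's theorem, the Morse lemma with parameters, and conservation and semicontinuity of the Milnor number. We also use that a germ $f$ with Milnor number $\mu$ is $(\mu+1)$-determined and satisfies $\mathfrak m^\mu\subset J(f)$, where $\mathfrak m$ is the maximal ideal.

## 2. A criterion

Fix positive integer weights $w_1,\dots,w_n$ and an integer $d\ge3$ larger than all of them. Put
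$$s\cdot x=(s^{w_1}x_1,\dots,s^{w_n}x_n),\qquad \rho(x)=\Big(\sum_i|x_i|^{2W/w_i}\Big)^{1/(2W)},\qquad W=\prod_i w_i.$$
The function $\rho$ is smooth away from $0$. It satisfies $\rho(s\cdot x)=|s|\rho(x)$, and $|x|\lesssim\rho(x)$ near $0$. Here $\lesssim$ means inequality up to a positive constant factor, and $\asymp$ means that both $\lesssim$ and $\gtrsim$ hold.

Let $f(x,t)=f_t(x)$ be holomorphic near the origin of $\mathbb C^n\times\mathbb C^r$. Suppose that all its monomials in $x$ have weight at least $d$. Let $g$ be the part of $f_0$ of weight $d$. We make three assumptions.

**(H1)** The critical set of $g$ in $\mathbb C^n\setminus\{0\}$ is a nonempty finite union of orbits $\mathbb C^*\cdot P_j$.

**(H2)** For each $j$ there is a coordinate hyperplane $E_j$ not containing $P_j$ such that the function $u\mapsto g(P_j+u)$ on $E_j$ has a non-degenerate critical point at $0$.

**(H3)** For each $j$ there are an integer $N_j>d$ and a holomorphic germ $P_j(s,t)$ with values in $P_j+E_j$ and $P_j(0,0)=P_j$, such that $\gamma_j(s,t)=s\cdot P_j(s,t)$ satisfies
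$$f_t(\gamma_j)=s^{N_j}\cdot(\text{unit}),\qquad s^{w_i}\,\frac{\partial f_t}{\partial x_i}(\gamma_j)\in(s^{N_j})\quad(1\le i\le n)$$
in $\mathbb C\{s,t\}$.

For fixed $t$, let $a_j(t)$ be the least order in $s$ of a component of $\gamma_j(s,t)$. Put
$$\Theta(t)=\max_j\frac{N_j}{a_j(t)}.$$

**Proposition 1.** *Under these assumptions:*

*(a) $f_t$ is a μ-constant, topologically trivial family of isolated singularities;*

*(b) $\mathcal L(f_t)+1\le\max(d,\Theta(t))$;*

*(c) if $\Theta(t)\ge d$, then $\mathcal L(f_t)+1=\Theta(t)$.*

The assumptions do not require $a_j(t)$ to be constant. This is the source of all our examples.

*Proof.* **Step 1: charts.** The function $\tilde f(s,x,t)=s^{-d}f(s\cdot x,t)$ is holomorphic near $\{0\}\times\mathbb C^n\times\{0\}$, and $\tilde f(0,x,0)=g(x)$.

Fix $j$, drop it from the notation, and set $k=N-d\ge1$. For $u\in E$ define
$$\pi_t(s,u)=s\cdot(P(s,t)+u)=\gamma(s,t)+s\cdot u .$$
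If $E=\{x_m=0\}$, the $m$-th component of $\pi_t$ is a nonzero constant times $s^{w_m}$. Hence $\pi_t$ is locally biholomorphic where $s\ne0$, and $\rho\circ\pi_t\asymp|s|$.

Write $F=f_t\circ\pi_t=s^d\Phi$, where $\Phi=\tilde f(s,P(s,t)+u,t)$. By (H3), the Taylor expansion of $\Phi$ in $u$ has the form
$$\Phi=s^kA(s,t)+s^kB(s,t)u+\Psi(s,u,t),\qquad A(0,0)\ne0,\quad\Psi\in(u)^2, \tag{1}$$
where $B(s,t)$ is a linear form on $E$. By (H2), the Hessian $\Psi_{uu}$ is invertible at the origin.

**Step 2: an estimate in the charts.** By (1), there are $c,C>0$ such that for all small $(s,u,t)$,
$$|d\,\Phi+s\Phi_s|\ge c|s|^k-C|u|^2,\qquad |u||\Phi_u|\ge c|u|^2-C|s|^k|u|.$$
Add $c/(2C)$ times the first inequality to the second. For small $u$, the resulting right side is $\gtrsim|s|^k+|u|^2$. Since $sF_s=s^d(d\,\Phi+s\Phi_s)$, we obtain
$$|sF_s|+|u||F_u|\gtrsim|s|^N+|s|^d|u|^2, \tag{2}$$
uniformly in $t$.

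**Step 3: an estimate outside the charts.** Choose $\varepsilon>0$ so small that, for every $j$, estimate (2) and the coordinate change of Step 6 are valid on a neighbourhood of $\{|s|,|u|,|t|\le2\varepsilon\}$. Let
$$\Omega=\bigcup_j\{s\cdot(P_j+u):\ s\in\mathbb C^*,\ u\in E_j,\ |u|<\varepsilon\}.$$
This set is open and $\mathbb C^*$-invariant. Suppose $x\in\Omega$ and $(x,t)$ is small. Since $P_j(s,t)\to P_j$ as $(s,t)\to0$, we can write $x=\pi_t(s,u)$ in one of the charts, with $|s|,|u|<2\varepsilon$.

By (H1), $\nabla g$ has no zero on the compact set $\{\rho=1\}\setminus\Omega$. So $|\nabla_x\tilde f|$ is bounded below there for small $(s,t)$. Equivalently,
$$\max_i\ \rho(x)^{w_i}\Big|\frac{\partial f_t}{\partial x_i}(x)\Big|\gtrsim\rho(x)^d\qquad(x\notin\Omega) \tag{3}$$
for small $x$, uniformly in $t$.

By (2) and (3), $f_t$ has no critical point in a punctured neighbourhood of $0$ that is independent of $t$. The origin is a critical point because $d>\max w_i$. By conservation of the Milnor number, $\mu(f_t)$ is finite and constant.

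**Step 4: proof of (b).** Fix $t$ and put $\theta=\max(d,\Theta(t))$. Outside $\Omega$, estimate (3) gives
$$|\nabla f_t|\gtrsim\rho^{d-1}\gtrsim|x|^{\theta-1}.$$

In a chart, put $a=a_j(t)$ and $R=|s|^a+|s||u|$. Since $\pi_t=\gamma+s\cdot u$, each of
$$|\pi_t|,\qquad |s\,\partial_s\pi_t|,\qquad |u|\,\|\partial_u\pi_t\|$$
is $\lesssim R$. At $x=\pi_t(s,u)$, the chain rule and (2) give
$$R\,|\nabla f_t(x)|\gtrsim|s|^N+|s|^d|u|^2\ge(|s|^a)^\theta+(|s||u|)^\theta\gtrsim R^\theta .$$
Therefore $|\nabla f_t(x)|\gtrsim R^{\theta-1}\gtrsim|x|^{\theta-1}$. This proves (b).

**Step 5: proof of (c).** Fix $t$ and a chart with $N/a=\Theta(t)\ge d$. Choose $i$ such that the $i$-th component of $\gamma$ is $\alpha s^a+\cdots$ with $\alpha\ne0$. Put $b=a-w_i$, so that $0\le b\le a-1$. We have $k\ge(a-1)d\ge3b$ and $k\ge1$, so $k>2b$.

Let $X=x_i\circ\pi_t$. We look for a curve on which
$$F_u=\lambda X_u,\qquad sF_s=\lambda\,sX_s.$$
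In these equations substitute $u=s^{k-b}\eta$ and $\lambda=s^{N-a}\nu$. Divide the first by $s^{N-b}$ and the second by $s^N$. By (1) and the inequality $k>2b$, they become
$$s^bB(s,t)+\Psi_{uu}(0,0,t)\,\eta-\nu\,dx_i|_E=O(s),\qquad NA(0,t)-a\alpha\nu=O(s).$$
Here $O(s)$ stands for $s$ times a holomorphic function of $(s,\eta,\nu)$.

At $s=0$ this is an affine system in $(\eta,\nu)$ with invertible linear part, and its solution has $\nu\ne0$. The implicit function theorem gives a holomorphic solution $(\eta(s),\nu(s))$.

Along the arc $\delta(s)=\pi_t(s,s^{k-b}\eta(s))$ we then have $df_t=\lambda\,dx_i$. So $|\nabla f_t(\delta(s))|\asymp|s|^{N-a}$. The $i$-th component of $\delta$ has order $a$, because $w_i+k-b>a$. Hence $\mathcal L(f_t)\ge(N-a)/a$. Together with (b), this proves (c).

**Step 6: topological triviality.** Consider a chart. By (1), the critical point of $u\mapsto\Phi(s,u,t)$ is $O(s^k)$. The critical value is therefore $s^kA+O(s^{2k})=s^k\kappa(s,t)$, with $\kappa$ a unit. The Morse lemma with parameters gives coordinates $(s,v,t)$ near the origin in which $\Phi=s^k\kappa+\sum v_i^2$. Put $\sigma=s\kappa^{1/N}$ and $v'=\kappa^{-d/(2N)}v$. In the coordinates $(\sigma,v',t)$,
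$$F=\sigma^N+\sigma^d\sum_i (v_i')^2,$$
which does not depend on $t$.

Fix $l\in\{1,\dots,r\}$. The field $\partial/\partial t_l$ of this coordinate system is holomorphic, annihilates $F$, and is tangent to $\{s=0\}$. It therefore preserves the ideal $(s^{w_i})$, which contains $x_i\circ\pi_t$. Push this field forward locally by $(s,u,t)\mapsto(\pi_t(s,u),t)$. Near each small $(x,t)$ with $x\in\Omega$, we obtain functions $\xi_{l1},\dots,\xi_{ln}$ with
$$\frac{\partial f}{\partial t_l}+\sum_i\xi_{li}\frac{\partial f}{\partial x_i}=0,\qquad|\xi_{li}|\le C'\rho^{w_i}, \tag{4}$$
where $C'$ does not depend on the point.

Near a point with $x\notin\Omega$ and $x\ne0$, choose $i$ attaining the maximum in (3). Put $\xi_{li}=-f_{t_l}/f_{x_i}$, and let the other components be zero. Since $|f_{t_l}|\lesssim\rho^d$, condition (4) holds again with a uniform constant.

Condition (4) is preserved by convex combinations. A partition of unity thus gives smooth functions $\xi_{li}$ satisfying (4) for all small $(x,t)$ with $x\ne0$.

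Now solve
$$\frac{dx_i}{d\tau}=\sum_l t_l\,\xi_{li}(x,\tau t),\qquad0\le\tau\le1.$$
Along a solution, $f(x(\tau),\tau t)$ is constant. By homogeneity, the first derivatives of $\rho$ in $x_i$ and $\bar x_i$ are $O(\rho^{1-w_i})$. So (4) gives $|d\rho/d\tau|\lesssim\rho$.

Hence solutions starting near $0$ exist on the whole interval, both forwards and backwards, and $\rho$ changes along them by a bounded factor. The time-one maps, extended by $h_t(0)=0$, form a continuous family of homeomorphism germs with $f_t\circ h_t=f_0$. ∎

## 3. Proof of Theorem A

Give $(x,y,z)$ the weights $(1,p,q)$, and put $d=2pq$. The first three summands of $f_t$ have weight $d$, and $y^M$ has weight $pM>d$. Thus
$$g=(Y-Z)^2+T+x^d,\qquad Y=y^q,\quad Z=z^p,\quad T=x^2y^2z^{2p-2}.$$

**(H1).** Suppose $g$ has a critical point with $xyz\ne0$. The equations $xg_x=yg_y=zg_z=0$ read
$$x^d=-\frac{T}{pq},\qquad Y(Y-Z)=-\alpha T,\qquad Z(Y-Z)=\beta T,$$
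where $\alpha=1/q$ and $\beta=(p-1)/p$ lie in $(0,1)$. Subtracting the last two equations gives $(Y-Z)^2=-(\alpha+\beta)T$. Therefore
$$|Y|^2=\frac{\alpha^2}{\alpha+\beta}|T|<|T|,\qquad|Z|^2=\frac{\beta^2}{\alpha+\beta}|T|<|T|.$$
So $|x|<|T|^{1/d}$, $|y|<|T|^{p/d}$ and $|z|<|T|^{q/d}$. Since $T$ is a monomial of weight $d$, this gives $|T|<|T|$, a contradiction.

If $x\ne0$ and $yz=0$, then $g_x=d\,x^{d-1}\ne0$. So every critical point has $x=0$. By Euler's identity it also has $g=0$, and hence $y^q=z^p$. Conversely, all such points are critical. Apart from the origin, they form the orbit of $P=(0,1,1)$.

**(H2).** Take $E=\{y=0\}$. The quadratic part of $g(x,1,1+\zeta)$ is $x^2+p^2\zeta^2$.

**(H3).** Take $P(s,t)=(t,1,1)$, so that $\gamma=(ts,s^p,s^q)$. The polynomials $y^q-z^p$, $xy-tz$ and $x^p-t^py$ all vanish on $\gamma$. Hence
$$f_t(\gamma)=s^{pM},\qquad\nabla f_t(\gamma)=(0,Ms^{p(M-1)},0). \tag{5}$$
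So (H3) holds with $N=pM$.

By Proposition 1, the family is μ-constant and topologically trivial.

For $t\ne0$ we have $a(t)=1$ and $\Theta(t)=pM>d$. Hence $\mathcal L(f_t)=pM-1$.

For $t=0$ we have $a(0)=p$, so $\mathcal L(f_0)\le\max(d,M)-1$. Equation (5) gives $\mathcal L(f_0)\ge M-1$. On the $x$-axis, $\nabla f_0=(d\,x^{d-1},0,0)$, which gives $\mathcal L(f_0)\ge d-1$. ∎

**The Milnor number.** Write $\partial_xf_0=x\varphi$ with $\varphi=2y^2z^{2p-2}+d\,x^{d-2}$. Then $\mu$ is the sum of the colengths of $(\varphi,\partial_yf_0,\partial_zf_0)$ and $(x,\partial_yf_0,\partial_zf_0)$.

The weighted initial forms $\varphi,g_y,g_z$ vanish together only at $0$. By the weighted Bézout formula, the first colength is $(d-2)(d-p)(d-q)/(pq)$. On $x=0$ we have $\partial_zf_0=-2pz^{p-1}(y^q-z^p)$, so the second is $(p-1)(2q-1)+p(M-1)$. Adding them gives
$$\mu=(d-1)(2p-1)(2q-1)+pM-d.$$
For $p=2$ and $M=7$ this equals $167$.

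## 4. Proof of Theorem B

A germ is *convenient* if it contains a pure power of each variable. It is *Newton non-degenerate* if, for each compact face of its Newton polyhedron, the sum of the terms on that face has no critical point in $(\mathbb C^*)^n$.

It suffices to treat $n=7$. In the variables $(x,y,z,v_0,v_1,v_2,v_3)$, with general constants $c_0,\dots,c_6$, put
$$\begin{aligned}f_t={}&v_1(y^4-z^3)+v_2(xyz^2-ty^3z)+v_3(v_0y^2-x^{12})\\&+c_0v_0^4+c_1v_1^2+c_2v_2^2+c_3v_3^2+c_4x^{31}+c_5y^{20}+c_6z^{16}.\end{aligned}$$
Every $f_t$ is convenient.

**Non-degeneracy.** For a fixed support, the Zariski closure of the set of degenerate coefficient vectors is a proper subset of the space of coefficients [K]. It is invariant under rescaling the variables. The five monomials
$$v_1y^4,\quad v_1z^3,\quad v_2xyz^2,\quad v_3v_0y^2,\quad v_3x^{12}$$
have linearly independent exponent vectors. So rescaling the variables brings any nonzero coefficients of these monomials to the values in $f_t$.

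It follows that $f_0$ is non-degenerate for general $c$, and that $f_t$ is non-degenerate for general $(c,t)$. For a fixed general $c$, only finitely many nonzero values of $t$ are excluded. So $f_t$ is non-degenerate for all small $t$.

**(H1).** Use the weights $(1,3,4,6,12,12,12)$ and $d=24$. The monomial $v_2y^3z$ has weight $25$. The polynomial $g$ is $f_0$ without its last three terms.

By Euler's identity, the critical points of $g$ lie on $\{g=0\}$. Apply Bertini's theorem to the linear system obtained by varying $c_0,\dots,c_3$. It shows that these points lie in the base locus $\{v_0=v_1=v_2=v_3=0\}$. On that locus, $g_{v_3}=-x^{12}$ and $g_{v_1}=y^4-z^3$. So the nonzero critical points form the orbit of $P=(0,1,1,0,0,0,0)$.

**(H2).** Take $E=\{y=0\}$ and write $z=1+\zeta$. The quadratic part of $g$ at $P$ along $E$ is
$$-3v_1\zeta+v_2x+v_3v_0+c_1v_1^2+c_2v_2^2+c_3v_3^2,$$
which is non-degenerate.

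**(H3).** Take $P(s,t)=(ts,1,1,t^{12}s^{12},0,0,0)$, so that
$$\gamma=(ts^2,\ s^3,\ s^4,\ t^{12}s^{18},\ 0,\ 0,\ 0).$$
The variables $v_1,v_2,v_3$ and the three brackets in $f_t$ all vanish on $\gamma$. Hence
$$f_t(\gamma)=c_5s^{60}+c_4t^{31}s^{62}+c_6s^{64}+c_0t^{48}s^{72}.$$
For $x,y,z,v_0$, the weighted derivatives in (H3) are, respectively,
$$31c_4t^{30}s^{61},\qquad20c_5s^{60},\qquad16c_6s^{64},\qquad4c_0t^{36}s^{60}.$$
The other three vanish. So (H3) holds with $N=60$.

By Proposition 1, the family is μ-constant and topologically trivial. For $t\ne0$ we have $\Theta(t)=60/2=30\ge d$, so $\mathcal L(f_t)=29$.

For $t=0$ we have $\Theta(0)=60/3=20$, so $\mathcal L(f_0)\le23$. Consider the arc $x=s$, $v_3=s^{12}/(2c_3)$, with all other coordinates zero. On it the only nonzero partial derivative of $f_0$ is $\partial_xf_0$, which has order $23$. Thus $\mathcal L(f_0)=23$. ∎

## 5. Proofs of Theorems C and D

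We now use several critical curves. Keep the weights $(1,p,q)$ with $q=p+1$. Let $r\ge2$ and $d=2rpq$. Choose $\lambda_1,\dots,\lambda_r\in\mathbb C^*$ with distinct $p$-th powers, and put
$$U_j(y,z)=z^p-\lambda_j^py^q,\qquad U=\prod_jU_j,\qquad\widehat U_j=U/U_j.$$
For $t\in\mathbb C^r$ define
$$V_t=z^{p-1}\Big(xy^{q(r-1)+1}-z\sum_j\frac{t_j\,\widehat U_j(y,z)}{\lambda_j\widehat U_j(1,\lambda_j)}\Big),\qquad W_t=\prod_j(x^p-t_j^py)^q.$$
The polynomials $U,V_t,W_t$ are weighted homogeneous of weight $rpq$. They vanish on every curve
$$\gamma_j(s,t)=(t_js,\ s^p,\ \lambda_js^q).$$
Fix a general constant $c$ and set $G_t=U^2+V_t^2+cW_t^2$.

Let $N_1,\dots,N_r>d$ be any integers. Every integer greater than $2pq$ is a non-negative integer combination of $p$ and $q$. So we can choose monomials $m_j(y,z)$ of weight $N_j-2(r-1)pq$. Define
$$f_t=G_t+\sum_j\widehat U_j^{\,2}\,m_j. \tag{6}$$

**Lemma 2.** *The family (6) is a μ-constant, topologically trivial family of isolated singularities. Put*
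$$\Theta(t)=\max\big(\{N_j:t_j\ne0\}\cup\{N_j/p:t_j=0\}\big).$$
*If $\Theta(t)\ge d$, then $\mathcal L(f_t)+1=\Theta(t)$.*

*Proof.* Here
$$g=G_0=U^2+x^2y^{2q(r-1)+2}z^{2p-2}+cx^d.$$
By Euler's identity and Bertini's theorem, its critical points lie in the base locus $\{x=U=0\}$ of the pencil obtained by varying $c$. All points of this locus are critical. Apart from the origin, it consists of the orbits of the points $P_j=(0,1,\lambda_j)$. This is (H1).

On the slice $y=1$, the quadratic part of $g$ at $P_j$ is a combination of $x^2$ and $(z-\lambda_j)^2$ with nonzero coefficients. This is (H2).

The polynomial $G_t$ and the summands $\widehat U_i^{\,2}m_i$ with $i\ne j$ vanish on $\gamma_j$ together with their gradients. The remaining summand is weighted homogeneous of weight $N_j$ and is nonzero at $(t_j,1,\lambda_j)$. This is (H3).

Finally, $a_j(t)=1$ if $t_j\ne0$, and $a_j(t)=p$ otherwise. Apply Proposition 1. ∎

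**Proof of Theorem C.** Take $r=e+1$. Put $N_j=\ell_j+1$ for $1\le j\le e$, and $N_r=p(\ell_0+1)$. Restrict the family to $t_r=0$. Then $N_r/p=\ell_0+1>d$, and $N_j/p\le\ell_0+1$ for all $j$. Lemma 2 gives the formula for $n=3$. For $n>3$, add squares of new variables. ∎

**Proof of Theorem D.** Take $r=2$, $\lambda_1=1$ and $\lambda_2=\omega$, where $\omega^p=-1$. If $n>3$, add the squares of $n-3$ new variables to $G_t$. For integers $K,K'>2q$, the family
$$f_t^{K,K'}=G_t+(z^p+y^q)^2y^K+(z^p-y^q)^2y^{K'}$$
has the form (6), up to these squares, with $N_1=p(2q+K)$ and $N_2=p(2q+K')$.

The substitution $(x,y,z)\mapsto(\omega x,y,\omega z)$ preserves $G_0$ and carries $f_0^{K,K'}$ to $f_0^{K',K}$. By Lemma 2, for small $\tau\ne0$ the germs
$$f=f^{K,K'}_{(\tau,0)},\qquad f'=f^{K',K}_{(\tau,0)}$$
are topologically right-equivalent. This proves the first assertion.

The critical set of $G_0$ is a curve. By Bertini's theorem, the restriction of $G_0$ to a general linear subspace $H$ of dimension $1\le i<n$ has finite Milnor number. Let $\mu_0$ be the largest of these numbers. By semicontinuity, $\mu(G_t|_H)\le\mu_0$ for each small $t$ and general $H$. The bound $\mu_0$ does not depend on $K$ or $K'$.

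Take $K,K'\ge\mu_0+2$ and $t=(\tau,0)$. Then $f-G_t$ and $f'-G_t$ lie in $\mathfrak m^{\mu_0+2}$. By finite determinacy, both $f|_H$ and $f'|_H$ are analytically right-equivalent to $G_t|_H$. Also
$$\mathfrak m^{\mu_0}\mathcal O_H\subset J(G_t|_H)\subset J(G_t)\mathcal O_H.$$
Nakayama's lemma then gives $J(f)\mathcal O_H=J(G_t)\mathcal O_H=J(f')\mathcal O_H$. This proves the second assertion.

Finally, choose $K'=\ell-2q$ and $K=p\ell-2q$ with $\ell$ large, and then choose $\tau$ small. Lemma 2 gives $\mathcal L(f)+1=p^2\ell$ and $\mathcal L(f')+1=p\ell$. ∎

## 6. Equality in Hickel's inequality

Hickel [H] proved that an ideal $I\subset\mathcal O_n$ of finite colength has multiplicity
$$e(I)\le\mathcal L^{(1)}(I)\cdots\mathcal L^{(n)}(I).$$
The conjecture at the end of [B1], in the case $J=\mathfrak m$, predicts the following when equality holds. For some $k\ge1$, the integral closure $\overline{I^k}$ equals $\overline{(g_1,\dots,g_n)}$, where the initial forms of the $g_i$ have no common zero other than $0$.

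**Proposition 3.** *The ideal $I=(x^2,\ xz^2+y^4,\ z^5)\subset\mathcal O_3$ is a counterexample.*

*Proof.* We have $e(I)=2\cdot4\cdot5=40$ and $\mathcal L^{(1)}(I)=2$.

Suppose the three generators have modulus at most $\epsilon\le1$. Then $|x|\le\epsilon^{1/2}$, $|z|\le\epsilon^{1/5}$ and $|y|\lesssim\epsilon^{9/40}$. So $\mathcal L^{(3)}(I)\le5$. On a general plane we also have $|z|\lesssim|x|+|y|$. There $|y|^4\lesssim\epsilon+\epsilon^{1/2}|y|^2$, whence $|y|\lesssim\epsilon^{1/4}$. So $\mathcal L^{(2)}(I)\le4$. Hickel's inequality is therefore an equality, and the mixed exponents are $2,4,5$.

Suppose $g_1,g_2,g_3$ are as predicted. By [B1, Theorem 4.3], their orders, listed increasingly, are the mixed exponents of the ideal they generate. So these orders are $2k,4k,5k$.

For the weights $(2,1,1)$, the ideal $I$ is homogeneous and generated in weights at least $4$. So $\overline{I^k}$ is homogeneous and contains only terms of weight at least $4k$. The initial form of $g_1$ must then be a multiple of $x^{2k}$. Consequently the initial form of $g_2$ is not divisible by $x$. Its $x$-free part $\phi(y,z)\ne0$ is exactly the component of $g_2$ of weight $4k$. Thus $\phi\in\overline{I^k}$.

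Along the arc $(-s^{20},s^9,s^8)$, the ideal $I$ has order $40$. So every element of $\overline{I^k}$ has order at least $40k$. But the monomials of $\phi$ have distinct orders along this arc, all at most $36k$. This is a contradiction. ∎

## 7. Remaining questions

Theorem B and [BKO] leave open the constancy of $\mathcal L$ in Newton non-degenerate μ-constant families for $n=4,5,6$.

Topologically equivalent isolated singularities always satisfy $\mathcal L(f')\le\mu\le\mathcal L(f)^n$. Theorem A with $M=2pq$ gives equivalent pairs with $\mathcal L(f')\asymp\mathcal L(f)^{3/2}$ as $p\to\infty$. We do not know the optimal exponent.
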